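# The 1/d expansions for self-avoiding walks, lattice trees and lattice animals diverge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical points of lattice trees and lattice animals on $\mathbb Z^d$ have asymptotic expansions in $1/d$ to all orders, with factorial error bounds. We then determine the large-order asymptotics of the coefficients for these two models and for self-avoiding walk. In all three cases the coefficients grow factorially and oscillate in sign, so the expansion has radius of convergence zero.

## 1. Results

Let $z_c=z_c(d)$ be the reciprocal of the growth constant of nearest-neighbour self-avoiding walks, lattice trees, or lattice (bond) animals on $\mathbb Z^d$. We study the expansion
$$2d\,z_c\sim\sum_{k\ge0}a_k\,d^{-k}.\tag{1}$$

**Previous results.** For walks, (1) goes back to Fisher and Gaunt [FG]. Hara and Slade [HS95] proved that it exists to all orders. Clisby, Liang and Slade [CLS] computed thirteen coefficients and found the last two to be negative. Graham [G] proved $|a_k|\le C^kk!$, with a matching error bound, and records that divergence is widely believed but unproved.

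For trees and animals, Mejía Miranda and Slade [MS] proved (1) through $a_2$. They posed the problems of existence to all orders, rationality of $ea_k$ for trees, divergence, and Borel summability.

Divergence is known for the exactly solvable spherical model, by work of Gerber and Fisher [GF]. See [K] for a recent account of these questions.

We solve the first three problems of [MS], and the divergence problem for walks. We do not prove Borel summability.

**Theorem 1.** For lattice trees and lattice animals there are $a_0,a_1,\dots$ and $C,d_0$ such that, for all $k\ge1$ and $d\ge d_0$,
$$\Big|2dz_c-\sum_{j<k}a_jd^{-j}\Big|\le C^kk!\,d^{-k}.$$
For trees $ea_j\in\mathbb Q$, and for animals $ea_j\in\mathbb Q[1/e]$.

Let $I_m,J_m$ be the Bessel functions, and put
$$S(v)=v-\log I_0(v).$$
Let $v(\tau)$ be the inverse of $S$ near $0$, and $\rho$ its radius of convergence. We show in Section 4 that its only singularities on $|\tau|=\rho$ are $t_*=S(v_*)$ and $\bar t_*$, where $I_0(v_*)=I_1(v_*)$ and
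$$v_*\approx1.28+2.98i,\qquad t_*\approx1.524+0.549i,\qquad \rho=|t_*|\approx1.620 .$$
As $\tau\to t_*$ we have $v'(\tau)\sim A(1-\tau/t_*)^{-1/2}$, where $A^2=-v_*/(2t_*)$.

**Theorem 2.** As $k\to\infty$, for self-avoiding walk,
$$a_k=\frac{2\,k!}{\sqrt{\pi k}}\Big[\operatorname{Re}\big(A\,t_*^{-k}\big)+o(\rho^{-k})\Big].$$
For lattice trees and for lattice animals,
$$a_k=\frac{k!}{e}\sqrt{\frac k\pi}\,\Big[\operatorname{Re}\big(A\,v_*\,t_*^{-k-1}\big)+o(\rho^{-k})\Big].$$

Thus in all three models $\limsup(|a_k|/k!)^{1/k}=1/\rho$, and **the series (1) diverges for every $d$**. The coefficients change sign infinitely often, with mean spacing $\pi/\arg t_*\approx9.08$.

**Method.** We write the series as a sum of random-walk diagrams and show that no diagram has a Borel singularity closer to the origin than $t_*$. Our estimates sum the diagrams only for small interaction strength $\lambda$. However, near the origin the Borel transform is entire in $\lambda$, and an argument of Hartogs then carries the result to $\lambda=1$.

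Throughout, $\varepsilon=1/d$. Constants $C,c>0$ do not depend on $d$, on the order, or on the graph under consideration.

## 2. The formal expansion

A *pattern* $T$ is a finite connected rooted multigraph. For walks we allow only paths rooted at an end, for trees only trees, and for animals all patterns. Let $n(T)$ be the number of edges and $\mu(T)=n(T)-|V(T)|+1$. Sums over $T$ run over isomorphism classes with weight $1/|\mathrm{Aut}\,T|$, where automorphisms fix the root and act on half-edges.

An *embedding* $\phi:V(T)\to\mathbb Z^d$ sends the root to $0$ and the ends of each edge to neighbouring sites. It need not be injective. Put
$$r(\phi)=|V(T)|-|\phi(V(T))|,\qquad W_\lambda(T,\phi)=(1-\lambda)^{r(\phi)} .$$
So $W_1$ is the indicator of injectivity. Let $y=z$ for walks and trees. For animals let $y=\log(1+z)$, which accounts for multiple edges. Then $\sum_{T,\phi}y^{n(T)}W_1$ is the generating function $\chi(z)$ of walks from $0$, or the generating function $g(z)$ of trees or animals containing $0$.

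Define polynomials $\kappa_j(\lambda)$ by
$$\sum_{j\ge1}\kappa_j\frac{x^j}{j!}=\log\Big(1+\sum_{j\ge1}(1-\lambda)^{j-1}\frac{x^j}{j!}\Big).$$
Then $\kappa_1=1$ and $\kappa_2=-\lambda$. Expanding $\log(1-\lambda e^{-(1-\lambda)x})$ gives
$$|\kappa_j|\le2^j\sum_{i\ge1}|\lambda|^i\,i^j\qquad(j\ge2,\ |\lambda|<1).\tag2$$

For a partition $\pi$ of $V(T)$ let $\kappa(\pi)=\prod_{B\in\pi}\kappa_{|B|}$. Let $T/\pi$ be the quotient multigraph, with all edges retained. By the exponential formula, $W_\lambda=\sum_\pi\kappa(\pi)$, summed over the $\pi$ on whose blocks $\phi$ is constant.

Let $M_\lambda(T,\phi)$ be the same sum restricted to those $\pi$ for which $T/\pi$ has no bridge. Inclusion–exclusion over sets $\mathcal A$ of bridges of $T$ gives
$$M_\lambda=\sum_{\mathcal A}(-1)^{|\mathcal A|}\prod_{\text{components of }T\setminus\mathcal A}W_\lambda ,\qquad\text{so}\qquad |M_\lambda|\le2^{n(T)}(1+|\lambda|)^{r(\phi)}.$$

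Call $(T,\phi)$ *closed* if it has no bridge after all vertices with equal images are identified. Only closed pairs have $M_\lambda\ne0$. A closed pair uses each of its coordinate directions at least twice, so it uses $\nu\le n(T)/2$ directions. Its orbit under lattice symmetries has size $2^\nu d(d-1)\cdots(d-\nu+1)$. Therefore
$$F(b,\eta)=\sum_{T:\,n(T)\ge1}\Big(\frac{b\varepsilon}2\Big)^{n(T)}(\lambda\eta)^{\mu(T)}\sum_\phi M_\lambda(T,\phi)$$
is a formal power series in $\varepsilon$, with coefficients polynomial in $b,\eta,\lambda$. Its $n$-edge part $F^{[n]}$ is a polynomial in $\varepsilon$ that vanishes to order at least $n/2$.

A *core* of $T$ is the component of the root after some set of bridges is deleted. The pieces attached to a core by bridges are its *branches*. Sorting partitions by the bridgeless component of the root in $T/\pi$ gives
$$W_\lambda(T,\phi)=\sum_{\text{cores }K}M_\lambda(K,\phi)\prod_{\text{branches}}W_\lambda .\tag3$$

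Take $\lambda=1$. For walks, (3) gives $\chi=(1+F)(1+b\chi)$ with $b=2dz$. The coefficients in (1) are obtained by formally solving the lace-expansion equation $1/\chi=0$ ([HS95], [G, §3]). So (1) is the formal solution $b$ of
$$b\,(1+F(b))=1.\tag4$$

For trees and animals put $\xi=2dy$, $\eta=e^{-\xi g}$ and $b=\xi/\eta$. The branches at each core vertex contribute $e^{\xi g}$. Hence (3) gives $g=\eta^{-1}(1+F(b,\eta))$, that is,
$$\log\eta=-b\,(1+F(b,\eta)),\qquad \xi=b\eta.\tag5$$
Solve (5) formally for $\xi=be^{-b}+O(\varepsilon)$ as a function of $b$. Let $\xi^*(\varepsilon)$ be its value at the critical point $b=1+O(\varepsilon)$. The recursion for the coefficients shows that $e\xi^*$ has coefficients in $\mathbb Q[1/e]$. For trees $F$ does not involve $\eta$, and they lie in $\mathbb Q$.

For example, for trees, with $s=1/(2d)$,
$$F=-\tfrac32b^2s+\big(\tfrac{10}3b^3+\tfrac{25}8b^4\big)s^2+\cdots,\qquad e\xi^*=1+\tfrac32s+\tfrac{115}{24}s^2+\cdots,$$
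in agreement with [MS].

**Lemma 3.** There is an absolute constant $C$ with the following property. For each $\Lambda\ge1$, the sum of $\Lambda^{r(\phi)+\mu(T)}$ over $n$-edge patterns and over orbits of embeddings using $\nu$ directions is at most $C_\Lambda C^nn^{n-\nu}$. Consequently, for bounded $b,\eta$ and for $|\lambda|\le\Lambda$,
$$|F^{[n]}|\le C_\Lambda\,(Cn|\varepsilon|)^{n/2}\qquad(\varepsilon\in\mathbb C,\ |\varepsilon|\le1/n),\tag6$$
with $C$ independent of $\Lambda$.

*Proof.* Suppose $V$ points are placed on $\mathbb Z^d$, with $\ell_x$ of them at $x$. Let $N$ be the number of adjacent pairs of points. Two distinct sites have at most two common neighbours, so
$$(2N)^2\le V\sum_x\ell_x\Big(\sum_{x'\sim x}\ell_{x'}\Big)^2\le3V^3\max_x\ell_x.\tag7$$

First let $T$ be a tree. We may sum over plane trees with weight $\prod_w1/c_w!$, where $c_w$ is the number of children of $w$. Explore $T$ depth first. An orbit is specified by the $\nu$ steps that open a new direction, and by at most $2n$ choices for each other step. For $\Lambda=1$ this gives the bound $C^nn^{n-\nu}$.

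We claim that for fixed $\delta>0$ the condition $r(\phi)\ge\delta n$ improves this by a factor $o(1)^n$. Call a vertex a *repeat* if its site was visited earlier. Call a site of the image *heavy* if it has more than $n^{2/3}$ neighbours in the image. By (7) there are at most $Cn^{5/6}$ heavy sites. At a cost $C^n$, specify which vertices are repeats and which lie on heavy sites.

A repeat has at most $Cn^{5/6}$ choices if its site is heavy or its parent's site is not. If at least $n/\sqrt{\log n}$ repeats are of this kind, the claim follows. Otherwise, for large $n$, only $h\le2n/\sqrt{\log n}$ vertices lie on heavy sites, and together they have $m\ge\delta n/2$ children. Then $\prod_w1/c_w!\le h^m/m!=o(1)^n$. This proves the claim.

A general pattern is a spanning tree together with $\mu$ further edges. These edges contribute at most
$$(\Lambda N)^\mu/\mu!\le n^\mu e^{\Lambda N/n}.$$
If $r(\phi)<\delta n$ and $n$ is large, then $N\le C\sqrt\delta\,n^2$ by (7). Choose $\delta=\delta(\Lambda)$ so small that $\Lambda^{r}e^{\Lambda N/n}\le2^n$ in this case. If $r(\phi)\ge\delta n$, the factor $o(1)^n$ absorbs $\Lambda^re^{\Lambda N/n}$. This proves the first assertion. Multiplying by the orbit size and using $\nu\le n/2$ gives (6). ∎

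## 3. Proof of Theorem 1

In this section $\lambda=1$. Let $G_z(x)$ be the generating function of clusters containing $0$ and $x$, and put $\chi=\sum_xG_z(x)$. Let $D$ be the step distribution of simple random walk.

We use the following results of [HS90, H, MS]; see [MS, §§2, 5, 6]. For $d\ge d_0$ and $z\le z_c$,
$$g\le4,\qquad 2dzg\le2,\qquad \int_{[-\pi,\pi]^d}\hat G_z(k)^4\frac{dk}{(2\pi)^d}\le C,\qquad\chi(z_c)=\infty .$$
Also $2dz_c\to1/e$ and $g(z_c)\to e$ as $d\to\infty$.

Pairing opposite steps gives $D^{*2m}(0)\le(m/d)^m$. By Cauchy–Schwarz in Fourier space,
$$\sup_x\,(D^{*m}*G_z*G_z)(x)\le C(m/d)^{m/2}.\tag8$$

Let $F^{\le N}=\sum_{n\le N}F^{[n]}$, and let $\xi,\eta,b$ take their actual values at $z$.

**Lemma 4.** For $z\le z_c$ and $1\le N\le d$,
$$\big|g-\eta^{-1}(1+F^{\le N}(b,\eta))\big|\le\Delta:=(CN/d)^{N/2}.$$

*Proof.* The subtracted term is the absolutely convergent sum obtained by keeping only cores with at most $N$ edges in (3). Let $K^*$ be the union of all closed connected subgraphs of $(T,\phi)$ containing the root. It is closed. If $n(K^*)\le N$, the truncation has no effect on $(T,\phi)$.

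The error is therefore at most $2^N$ times the total weight $\sum y^{n(T)}$ of triples $(T,\phi,K)$ with $n(K^*)>N$, of two kinds:

- $K$ is a closed core with at most $N$ edges, and $\phi$ is injective on each branch;
- $\phi$ is injective and $K$ is the root. Here we regard all of $T$ as one branch.

Starting from $K$, we enlarge a closed subgraph $K'\subsetneq K^*$ as follows. Take an edge $f$ of $K^*\setminus K'$ with an end in $K'$.

- If $f$ lies on a cycle of $T$, follow that cycle until it returns to $K'$, and add this path.
- Otherwise $f$ is a bridge of $T$, and two vertices of $K^*$ on opposite sides of $f$ have the same image. They do not lie in a common branch. Add shortest paths from $K'$ to both.

Call the added part an *ear*. The enlarged graph is closed. So we eventually reach a closed $K'$ with $n'\le N$ edges whose next ear has more than $m=N-n'$ edges. Let $K''$ consist of $K'$ and initial segments of the paths of that ear, of total length $m$.

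Fix the embedded $K''$ and its subgraph $K$, and sum over the rest of $T$. Branches disjoint from $K''$ contribute at most $e^{\xi g|V(K)|}$. Deleting the edges of $K''$ cuts the other branches into injective clusters, each containing a vertex of $K''$. Each such cluster contributes at most $g$.

The exceptions are the one or two clusters that carry the rest of the ear. Each of these contributes a factor $G_z$, or $\xi D*G_z$ if the path must first enter a new branch. The resulting convolution joins the tips of the two initial segments, or joins one tip to a vertex of $K'$.

Summing over the initial segments produces $\xi^mD^{*m}$. There are at most $C^N$ choices for $K\subset K'$, the attachment points and the segment lengths. By Lemma 3, closed graphs $K'$ with $n'$ edges have total weight at most $C(Cn'/d)^{n'/2}$. Now apply (8) and sum over $n'$. ∎

We also need the standard mean-field bound of Bovier–Fröhlich–Glaus and Tasaki–Hara, uniformly in $d$. A cluster containing three given sites is a bond-disjoint union of three clusters joining them to a common site. Deleting a marked bond therefore gives
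$$z\chi'\le2dz\,(\chi^3+g\chi^3+\chi^2)\le C\chi^3 .$$
Since $\chi(z_c)=\infty$, it follows that $\chi(z)\ge c\,(\log(z_c/z))^{-1/2}$. Also $zg'\ge\chi-g$. Hence $g(z_c)-g(z)\ge c\,(1-z/z_c)^{1/2}$ when $z/z_c$ is near $1$. Writing $\xi_c,b_c$ for the values at $z_c$, we obtain
$$0\le\xi_c-\xi\le C\,(b_c-b)^2 .\tag9$$

Let $X_N(b)$ be the function $\xi(b)$ defined by (5) with $F^{\le N}$ in place of $F$. By (6), it is holomorphic and uniformly close to $be^{-b}$ for $|b-1|\le\frac12$ and $|\varepsilon|\le c/N$. Its critical point $b_N$ near $1$ and its critical value $\xi_N$ are therefore bounded holomorphic functions of $\varepsilon$ on that disc.

Suppose $d\ge d_0$ and $d\ge C'N$, with $C'$ large. The function $b(z)$ increases continuously to $b_c$, which is close to $1$. By Lemma 4, $\xi=X_N(b)+O(\Delta)$ whenever $b(z)\ge3/4$.

If $b_c\ge b_N$, monotonicity of $\xi$ gives $\xi_c=\xi_N+O(\Delta)$. If $a=b_N-b_c>0$, apply (9) at $b=b_c-\sqrt\Delta$. Since $X_N''\le-c$ near $1$, we get $ca\sqrt\Delta\le C\Delta$. So $a=O(\sqrt\Delta)$, and again $\xi_c=\xi_N+O(\Delta)$.

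Take $N=2k$. The Taylor series of $\xi_N$ agrees with $\xi^*$ through order $k$. Cauchy's estimate bounds the $k$th coefficient by $(Ck)^k$, and gives the required error bound for $d\ge C''k$. For $d<C''k$ the error bound follows from the coefficient bounds alone.

Finally, $2dz_c=\xi_c$ for trees, and $2dz_c=(2/\varepsilon)(e^{\varepsilon\xi_c/2}-1)$ for animals. ∎

## 4. The inverse of S

Put $\psi_m=I_m/I_0$ and $\psi=\psi_1$. Then $S'=1-\psi$ and $\psi'=1-\psi/v-\psi^2$. We use these classical facts [W]:

- $|J_0(y)|\le\sqrt{2/(\pi y)}$ and $|J_1(y)|\le0.582$ for $y>0$.
- The positive zeros of $J_0$ lie in the intervals $(n\pi+\frac{3\pi}4,\,n\pi+\frac{7\pi}8)$, and are more than $3$ apart.
- $I_0(v)=\prod_j(1+v^2/j^2)$, where $j$ runs over these zeros.

In this section $v=x+iy$. We have $|I_m(v)|\le I_0(x)$. Together with the product formula, this gives, for $0\le y<2.4$,
$$|\psi_m(v)|\le\frac{I_0(x)}{|I_0(v)|}\le\frac1{J_0(y)},\qquad\qquad\operatorname{Im}S(v)\ge y\ \text{ if }x\le0.\tag{10}$$
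Since $S''=\sum_{\pm j}(v-ij)^{-2}$, we also have
$$|S''|\le\frac1{x^2}+\frac\pi{3x}\quad(x>0),\qquad\qquad|S''|\le\psi'(1.5i)<1.5\quad(y=1.5).\tag{11}$$
At fraction $\theta$ along a segment of length $l$, the function $S$ differs from its linear interpolant by at most $\frac12\theta(1-\theta)l^2\max|S''|$.

The following values come from the power series of $I_0$, and are correct to $10^{-4}$.

| $v$ | $S(v)$ | $v$ | $S(v)$ |
|---|---|---|---|
| $1.5i$ | $0.6698+1.5000i$ | $2.1$ | $1.2054$ |
| $0.7+1.5i$ | $1.0769+0.8519i$ | $1.7+2.4i$ | $1.4713+0.5174i$ |
| $1.4+1.5i$ | $1.2317+0.5228i$ | $1.45+2.75i$ | $1.5130+0.5460i$ |
| $2.1+1.5i$ | $1.3517+0.3637i$ | $1.28+2.98i$ | $1.5241+0.5494i$ |

At $1.28+2.98i$ we have $|S'|<2\cdot10^{-4}$ and $|S''|>0.3$, and $|S'''|<3$ nearby. By Rouché's theorem, $S'$ has a zero $v_*$ within $10^{-3}$ of this point. Note that $S''(v_*)=1/v_*$.

Let $U$ be the image of the disc $|\tau|<\rho$ under $v(\cdot)$.

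**Lemma 5.** We have $\rho=|t_*|\le1.63$. The set $U$ is bounded, and $v(\cdot)$ extends continuously to the closed disc. The function $S$ is holomorphic near $\bar U$, and its only critical points in $\bar U$ are $v_*$ and $\bar v_*$, which lie on $\partial U$.

*Proof.* *The bound on $\rho$.* Consider the polygon through
$$0,\quad 2.1,\quad 2.1+1.5i,\quad 1.7+2.4i,\quad 1.45+2.75i,\quad 1.28+2.98i,\quad v_* .$$
On its real segment $0\le S\le1.21$. On the remaining segments, the table and (11) give $|S|<1.63$. If $\rho>1.63$, the identity $v(S(w))=w$ would continue along the polygon, contradicting $S'(v_*)=0$.

So $\rho\le1.63<\pi$. Hence $\tau=-\operatorname{Log}(e^{-v}I_0(v))$ on $U$, and $v(\cdot)$ is injective. Its coefficients are real, so $\operatorname{Im}v$ and $\operatorname{Im}\tau$ have the same sign.

*Confinement.* We claim that $U\subset\{x>0\}\cup\{|y|<1.63\}$. Follow a ray from $0$ in the upper $\tau$-plane, and suppose that $v(\tau)$ leaves this set. By (10), the first exit is at a point $iy$ with $y>1.63$.

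At that point, put $\varphi=\operatorname{Im}\tau\in(0,1.63)$. Then $y=n\pi+\varphi$ with $n\ge1$, and
$$\operatorname{Re}\tau=-\log|J_0(y)|\ge\tfrac12\log(\pi y/2).$$
Write $\psi(iy)=ip$, where $p=J_1(y)/J_0(y)$. The next zero of $J_0$ lies at distance at least $3\pi/4-\varphi$ from $y$. Sturm comparison of $\sqrt y\,J_0(y)$ with the sine function gives
$$p\le\cot(3\pi/4-\varphi)+1/(2y).$$

If $\varphi\le1.2$, then $p\varphi<0.73<\operatorname{Re}\tau$. If $\varphi>1.2$, then $\operatorname{Re}\tau>0.959$, so $\varphi<1.32$ and $p\varphi<0.94$. In both cases
$$\operatorname{Re}\big(\tau v'(\tau)\big)=\frac{\operatorname{Re}\tau-p\varphi}{1+p^2}>0 .$$
The path is therefore moving to the right, which is impossible at a first exit. This proves the claim.

*Boundary behaviour.* On $U$ we have $e^{-\rho}\le|e^{-v}I_0(v)|\le e^\rho$. As $v\to\infty$, this quantity tends to $0$ in the right half-plane, and by (10) it tends to $\infty$ in the left half-strip. So $U$ is bounded.

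The formula $S=-\operatorname{Log}(e^{-v}I_0)$ extends $S$ to a neighbourhood of $\bar U$. The cluster set of $v(\cdot)$ at a boundary point is connected and lies in a discrete fibre of $S$, so it is a single point. This gives continuity. By the definition of $\rho$, some point of $\partial U$ is a critical point of $S$.

*The critical points.* A critical point has $x>0$, because $\operatorname{Re}\psi$ has the sign of $x$. We have
$$e^{-v}I_0=\frac1\pi\int_0^2\frac{e^{-vY}\,dY}{\sqrt{Y(2-Y)}},\qquad e^{-v}(I_0-I_1)=\frac1\pi\int_0^2\frac{Ye^{-vY}\,dY}{\sqrt{Y(2-Y)}}.$$
The second integral has positive real part when $|y|\le\pi/4$. For $x,y>0$, deform both integrals to the rays $Y=t/v$ and $Y=2+t/v$, $t>0$. Since $|1-t/(2v)|\ge y/|v|$, the first gives
$$|e^{-v}I_0(v)|\le(1+e^{-2x})/\sqrt{2\pi y}.\tag{12}$$
The second shows that critical points satisfy $e^{2v}=-4ivP_+/P_-$, where
$$P_+=\mathbb E\Big(1+\frac t{2v}\Big)^{1/2},\qquad P_-=\mathbb E\Big(1-\frac t{2v}\Big)^{-1/2}.$$
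Here $t$ is Gamma distributed, with shape $\frac12$ in $P_+$ and shape $\frac32$ in $P_-$.

On the upper half-plane, the imaginary part of $\Theta=\log(vP_+/P_-)$ lies between $\frac12\arg v$ and $\frac12(\pi+\arg v)$. The Schwarz–Pick lemma applied to $e^\Theta$ gives $|\Theta'|\le1/y$. So $2v-\Theta$ is injective on $y>\frac12$.

The critical point equation is $2v-\Theta=\log4-i\pi/2+2\pi in$ with $n\in\mathbb Z$. It has at most one solution for each $n$, and that solution has $n\pi-\frac\pi4<y<n\pi+\frac\pi8$. The value $n=0$ gives no critical point, and $n=1$ gives $v_*$.

For $n\ge2$ we have $y>7\pi/4$. Also $e^{2x}\ge4y$, because $|P_+|\ge1$ and $|P_-|\le(|v|/y)^{1/2}$. Then (12) is less than $0.18<e^{-1.63}$, so the point is not in $\bar U$. ∎

**Lemma 6.** If $s=|\tau|<\rho$ and $m\ge1$, then $|\psi_m(v(\tau))|\le\mathsf x(s)^m$, where

| $s$ | $[0,1]$ | $(1,1.07]$ | $(1.07,1.18]$ | $(1.18,1.3]$ | $(1.3,\rho)$ |
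|---|---|---|---|---|---|
| $\mathsf x(s)$ | $\frac s2e^{0.44s}$ | $1$ | $1.4$ | $2.14$ | $3$ |

*Proof.* For $x\ge0$ we have $|e^{-v}I_m|\le1$, and Phragmén–Lindelöf gives $|e^{-v}I_1|\le0.582$. So $|\psi_m|\le e^s$ and $|\psi|\le0.582e^s$. For $x\le0$, (10) gives $|\psi_m|\le1/J_0(s)$. These bounds prove the last two columns.

Next, $|S|>1.18$ on the line $y=1.5$. For $x\le0$ use (10). For $x\ge2.1$ use $\operatorname{Re}S(v)\ge S(x)$. At the four tabulated points of the line, $0.8\operatorname{Re}S+0.6\operatorname{Im}S>1.29$, and the interpolation error between them is less than $0.1$. Thus $|y|<1.5$ when $s\le1.18$.

Let $j'$ run over the positive zeros of $J_1$, and put
$$\omega=1-\frac{I_0I_2}{I_1^2}=\sum_{j'}\frac{4j'^2}{(v^2+j'^2)^2}.$$
In the strip $|y|\le1.5$ we have $|\omega|\le\omega(1.5i)<0.62$. Moreover
$$\frac{d\psi}{d\tau}=\frac{1+\psi}2-\frac{\omega\psi^2}{2(1-\psi)}.$$
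Integrating along rays gives $|\psi|\le X(s)$ for $s\le1.18$, where $X$ is defined by
$$s=\int_0^{X(s)}\Big(\frac{1+t}2+\frac{0.31\,t^2}{|1-t|}\Big)^{-1}dt .$$
The integrand is $2(1-t)/(1-0.38t^2)$ for $t<1$ and $2(t-1)/(1.62t^2-1)$ for $t>1$. The integral exceeds $1.002$, $1.075$ and $1.181$ at $X=0.77$, $1$ and $1.4$ respectively. Since $1/J_0(1.5)<1.4^2$, the third column follows, using (10) for $m\ge2$.

For $s\le1.07$ we have
$$|v|\le\int_0^s\frac{ds'}{1-X(s')}\le\frac{2X(s)}{0.62}.$$
In the strip, the partial fraction expansion gives $|I_{m+1}/I_m|\le0.3|v|$ for $m\ge1$. Hence $|\psi_m|\le X(s)^m$, which proves the second column.

Finally, $X(s)=s/2+s^2/8+\cdots$ has nonnegative Taylor coefficients, and $X(1)\le0.77$. So on $[0,1]$,
$$2X(s)/s\le1+s/4+0.29s^2\le e^{0.44s}.\qquad∎$$

## 5. A single diagram

Define the Borel transform by
$$\mathcal B\Big(\sum_kF_k\varepsilon^k\Big)(\tau)=\sum_{k\ge1}F_k\frac{\tau^{k-1}}{(k-1)!}.$$
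Multiplication by $d$ corresponds to $\partial_\tau$. Laplace integrals below denote their formal expansions at the origin, so $\mathcal B$ maps $\int_0e^{-d\tau}B(\tau)\,d\tau$ to $B$.

Let $H$ be a connected bridgeless multigraph with $E\ge1$ edges and $V$ vertices, and put $\ell=E-V+1$. From now on
$$b=1/(1+u\varepsilon),\qquad|u|\le3 .$$
Let $H_{\mathbf n}$ be obtained from $H$ by replacing each edge $f$ with a path of length $n_f\ge1$. Define
$$A_H=\sum_{\mathbf n}(b\varepsilon/2)^{\sum n_f}\,\#\{\text{embeddings of }H_{\mathbf n}\}.$$

Two edges are *in series* if they are equal or together form an edge cut. This is an equivalence relation. Deleting a class $K$ with $j_K$ edges leaves $j_K$ bridgeless components arranged in a cycle, which we call its *beads*. A bead without edges is *trivial*. It is a vertex of degree two in $H$.

**Proposition 7.** There is a connected open neighbourhood $\Omega$ of $\bar U$, independent of $H$, with the following property. Let $m\in\{1,2\}$, and suppose that each class of $H$ has at most $m$ trivial beads. Then
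$$f_H(v)=S'(v)^{2m+1}\,(\mathcal BA_H)(S(v))$$
extends holomorphically to $\Omega$, and $|f_H|\le C^E/\ell!$ there. At $v_*$, up to a pole of order at most $2m$ in $v$, the function $\mathcal BA_H$ equals $\gamma_H\,\partial_\tau^m(1/S')$, where
$$\gamma_H=e^{-uv_*}\sum_K\frac{v_*^{\,j_K-1}}{(j_K-1)!}\prod_{\text{nontrivial beads }H'\text{ of }K}[\varepsilon]A_{H'}.\tag{13}$$
The sum is over the classes with exactly $m$ trivial beads. The same holds at $\bar v_*$, with $\bar v_*$ in place of $v_*$.

The proof has four steps.

### Step 1: the action

Let $(\alpha_f)$ be a uniformly random $\mathbb R/2\pi\mathbb Z$-valued flow on $H$. Its values outside any spanning tree are independent and uniform. Put
$$Z(t)=\mathbb E\exp\sum_ft_f\cos\alpha_f .$$
By Fourier inversion, the number of embeddings of $H_{\mathbf n}$ is $\prod_f(2\partial_{t_f})^{n_f}Z^d$ at $t=0$. Termwise integration therefore gives
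$$A_H=\int_{t\ge0}e^{-(d+u)\sum t_f}\,\Big(\prod_f\partial_{t_f}\Big)Z(t)^d\,dt .\tag{14}$$

Edges in series carry the same flow up to sign, so $Z$ depends only on the sums $v_K=\sum_{f\in K}t_f$. Contract all but one edge of each class. The resulting graph $H^\circ$ is 3-edge-connected or has a single vertex. Expanding in Fourier series,
$$Z=(1+Q)\prod_KI_0(v_K),\qquad Q=\sum_{h\ne0}\prod_K\psi_{|h_K|}(v_K),$$
where $h$ runs over the gradients of integer-valued functions on the vertices of $H^\circ$. In the coordinates $\tau_K=S(v_K)$, the action is
$$S_H:=\sum_ft_f-\log Z=\sum_K\tau_K-q,\qquad q=\log(1+Q).$$

Let $\mathcal D=\{|\tau_K|<\rho\text{ for all }K,\ \sum_K|\tau_K|\le1.85\}$. Let $L$ be the sum of all the $|\tau_K|$ except the largest. We claim that on $\mathcal D$,
$$|Q|\le\tfrac14,\qquad|q|\le0.215,\qquad\text{and}\quad|q|\le L^2/2\ \text{ if }L\le0.22.\tag{15}$$

Every integer gradient is a sum of oriented minimal cuts with no cancellation on any edge. Put $\mathsf x_K=\mathsf x(|\tau_K|)$, $\mathsf x^B=\prod_{K\in B}\mathsf x_K$ and $P=\sum_B\mathsf x^B$, where $B$ runs over the minimal cuts of $H^\circ$. If $P<1$, Lemma 6 gives
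$$1+|Q|\le\prod_B\frac{1+\mathsf x^B}{1-\mathsf x^B}\le\frac{1+P}{1-P}.\tag{16}$$

To bound $P$ we use the Lagrangian method of Motzkin–Straus and Sidorenko. Take a family of $j$-sets, no two of which share $j-1$ elements. Maximise $p(w)=\sum_B\prod_{i\in B}w_i$ over probability vectors $w$. At a maximiser with support of size $n\ge j$, every partial derivative on the support equals $jp$. Their sum is at most the elementary symmetric polynomial of degree $j-1$. Hence
$$p\le\binom n{j-1}\frac1{j\,n^j}.$$
This is at most $1/4$ for $j=2$, at most $1/27$ for $j=3$, and at most $0.096/j!$ for $j\ge4$. So for weights of total $Y\le1$, the sizes $j\ge3$ together contribute at most $0.042Y^3$.

This applies to the minimal cuts of each size, since cuts of $H^\circ$ have at least three edges and the symmetric difference of two cuts is a cut. It also applies to the cuts through a fixed edge, with that edge removed.

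If all $|\tau_K|\le1$, we get $P\le e^{0.44\cdot1.85}\cdot0.042\cdot0.925^3<0.076$. In general, label the largest coordinate $\tau_1$. If $L\le1$, then
$$P\le e^{0.44L}\Big[\mathsf x_1\frac{L^2}{16}+0.042\,(1+\mathsf x_1)\frac{L^3}8\Big].\tag{17}$$
In the last four columns of Lemma 6, $L$ is at most $0.85$, $0.78$, $0.67$, $0.55$ respectively. Then (17) is at most $0.076$, $0.084$, $0.088$, $0.077$. For $L\le0.22$ it is at most $0.22L^2$. With (16), this proves (15).

Fix a bounded neighbourhood $\Omega_0$ of $\bar U$ on whose closure $S$ is holomorphic, with no critical points other than $v_*,\bar v_*$. The $\psi_m$ are bounded on $\Omega_0$ uniformly in $m$. So the proof of (17) gives a $\delta_1>0$ such that $|Q|\le\frac14$ and $|q|\le CL_K^2$ on
$$\mathcal D_K=\Big\{v_K\in\Omega_0,\ \ L_K:=\sum_{K'\ne K}|\tau_{K'}|\le\delta_1\Big\}.$$
On $\mathcal D$ and on each $\mathcal D_K$ we have $\sum|v_{K'}|\le C$ and $|Z|\ge c$.

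### Step 2: the amplitude

Put
$$Z(t,\zeta)=\mathbb E\prod_f(1+\zeta_f\cos\alpha_f)\,e^{t_f\cos\alpha_f}.$$
This agrees with $Z(t+\zeta)$ modulo the squares $\zeta_f^2$. So (14) becomes
$$A_H=\sum_{p=1}^Ed^{\,p}\int e^{-dS_H}\,\mathsf a_p\,dt,\qquad \mathsf a_p=\frac{e^{-u\sum v_K}}{p!}\,[\zeta_1\cdots\zeta_E]\Big(\log\frac{Z(t,\zeta)}{Z(t)}\Big)^p.\tag{18}$$

Let $\zeta^0_f=1/V$ on a spanning tree and $\zeta^0_f=1$ elsewhere. The flows outside the tree are independent, and $1+\cos\alpha_f\ge0$ has mean one. So $Z(t,\zeta^0)\le e^{1+\sum v_K}$ when all $v_K\ge0$.

All Taylor coefficients of $Z$ in the variables $(v_K,\zeta_f)$ are nonnegative. It follows that $|Z(t,\zeta)-Z(t)|\le C\delta$ on $\mathcal D$ and on each $\mathcal D_K$, provided $|\zeta_f|\le\delta\zeta_f^0$ and $\delta\le1$. For small fixed $\delta$, Cauchy's estimate gives
$$|\mathsf a_p|\le C^EV^V/p!.\tag{19}$$

### Step 3: continuation

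Let $\mathsf a$ be a function of the $v_K$ that is holomorphic and bounded by $1$ on $\mathcal D$ and on each $\mathcal D_K$. Put $\mathcal J=\mathcal B\int e^{-dS_H}\mathsf a\,dt$. If there is only one class, then
$$\mathcal J(S(v))=\frac{\mathsf a(v)\,v^{E-1}}{(E-1)!\,S'(v)} .$$
Suppose there are $n\ge2$ classes. We show that $\mathcal J(S(v))$ is holomorphic and bounded by $C^E/E!$ on a fixed neighbourhood of $\bar U$.

In the coordinates $\tau_K$ the amplitude is
$$\tilde{\mathsf a}=\mathsf a\prod_K\frac{v(\tau_K)^{j_K-1}\,v'(\tau_K)}{(j_K-1)!}.$$
Fix a small $\delta_0>0$. Split the orthant into the disjoint cones $\{L_K<\delta_0\tau_K\}$ and the remaining region.

*The remaining region.* Write $\tau_K=r\theta_K$ with $\sum\theta_K=1$, and put $R=\min(1.85,\ \rho/\max\theta_K)$. Consider the circle $|r|=R$.

- If $R=1.85$, then $R-|q|\ge1.635\ge\rho+0.005$ by (15).
- Otherwise $R=\rho+L$ with $L\ge\delta_0\rho$, and (15) gives $R-|q|\ge\rho+\min(0.005,\ \delta_0\rho/2)$.

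Decrease $R$ slightly and apply Rouché's theorem. For some $\delta>0$ depending only on $\delta_0$, the equation $r-q(r\theta)=\tau$ has a holomorphic solution $r(\tau,\theta)$ on $|\tau|<\rho+2\delta$, with all $|r\theta_K|\le\rho-\delta$. This region contributes
$$\int r^{n-1}\,\partial_\tau r\;\tilde{\mathsf a}(r\theta)\,d\theta$$
to $\mathcal J$. We have $|v(\tau)|\le C|\tau|$, and the integral of $\prod_K\theta_K^{j_K-1}/(j_K-1)!$ over the simplex is $1/(E-1)!$. So this contribution is holomorphic and at most $C^E/E!$ on $|\tau|<\rho+\delta$.

*The cone of $K$.* Keep $v_K$ as a coordinate, and write the other coordinates as $w\theta'$, with $\theta'$ in a simplex. Since $|q|\le C|w|^2$, we may use $\tilde w=w-q$ in place of $w$, for $v_K\in\Omega_0$ and $|\tilde w|$ below a fixed constant. Then $S_H=S(v_K)+\tilde w$.

Let $\hat{\mathsf a}(v_K,\tilde w;\theta')$ be the amplitude in these coordinates. It is holomorphic. By the same simplex integral, its supremum integrates over $\theta'$ to at most $C^E/E!$. The cone contributes
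$$\int d\theta'\int_{v_0}^{v}\hat{\mathsf a}\big(\tilde v,\,S(v)-S(\tilde v);\,\theta'\big)\,d\tilde v\tag{20}$$
to $\mathcal J(S(v))$. Here $v_0=v(\theta_Kr(\tau,\theta))$, where $\tau=S(v)$ and $\theta$ is the boundary direction of the cone corresponding to $\theta'$.

By the previous case, $v_0$ is holomorphic on $|\tau|<\rho+\delta$. Also $|\theta_Kr-\tau|\le C\delta_0$, and $v(\cdot)$ is uniformly continuous on the closed disc. So if we first choose $\delta_0$ small, and then a sufficiently thin neighbourhood of $\bar U$, the distance $|v-v_0|$ is uniformly as small as we wish there. Integrating along the straight segment in (20) gives the required continuation and bound.

Now choose $\Omega$ with closure inside this neighbourhood. Near $\partial\Omega$ the map $S$ is locally invertible, so applying $\partial_\tau^p$ there costs at most $C^pp!$. By (18) and (19), $(\mathcal BA_H)(S(v))$ is meromorphic on $\Omega$, with poles only at $v_*,\bar v_*$. On $\partial\Omega$ it is bounded by
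$$C^EV^V/E!\le C_1^E/\ell!.\tag{21}$$

### Step 4: the poles

For $v$ near $v_*$, split the inner integral in (20) at $v_*$. The part from $v_0$ to $v_*$ is holomorphic in $\tau$ near $t_*$, so its $\tau$-derivatives have no pole. In the other part, expand $\hat{\mathsf a}$ in powers of $\tilde w$. This produces iterated $\tau$-integrals from $v_*$, which are holomorphic in $v$.

Applying $\partial_\tau^p$ and summing over $p$, we find that the polar part of $\mathcal BA_H$ is that of
$$\sum_K\sum_{i\ge0}\partial_\tau^i\Big(\frac{c_{K,i}(v)}{S'(v)}\Big).\tag{22}$$
Here $c_{K,i}(v)$ is the coefficient of $d^{\,i}$ in the formal series $c_K(v)$ obtained by integrating (14) over the slice $v_K=v$ and multiplying by $e^{dS(v)}$. This description also holds when there is only one class.

We compute $c_K$ for small $v$; the result then holds on $\Omega$ by analyticity. Write $Z^d$ as an expectation over a $d$-dimensional flow, and condition on its value $\alpha\in[-\pi,\pi]^d$ along $K$. The beads are then independent, and
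$$c_K(v)=e^{-uv}\frac{v^{j_K-1}}{(j_K-1)!}\;d^{\,j_K}\Big\langle\hat D(\alpha)^{j_K}\prod_{\text{nontrivial beads }H'}A_{H'}(\alpha)\Big\rangle_v .$$
The average is with respect to the product of the densities $e^{v\cos\alpha_i}/(2\pi I_0(v))$. The series $A_{H'}(\alpha)$ is defined like $A_{H'}$, with an extra factor $e^{i\alpha\cdot x}$, where $x$ is the displacement between the two attachment points of the bead.

Sum over orbits of embeddings, and remove the condition that directions be distinct by inclusion–exclusion. This shows that each coefficient of $A_{H'}(\alpha)$ is a polynomial in the averages $d^{-1}\sum_i\cos(l\alpha_i)$, $l\ge1$. Under $\langle\cdot\rangle_v$, such a polynomial has mean equal to its value at $(\psi_l(v))_l$, plus $O(\varepsilon)$.

A nontrivial bead is bridgeless, so $A_{H'}(\alpha)=O(\varepsilon)$. Its coefficient of $\varepsilon$ comes from subdivisions with two edges, for which $|x|\le1$. That coefficient is therefore an affine function of $\hat D(\alpha)$.

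Hence $c_K=O(d^{\,m'})$, where $m'$ is the number of trivial beads of $K$. Its leading coefficient is obtained by replacing $\hat D(\alpha)$ with $\psi(v)$. Since $\psi(v_*)=1=\hat D(0)$, formula (22) gives (13), and shows that the pole has order at most $2m+1$.

The bound on $f_H$ now follows from (21) and the maximum principle. ∎

## 6. Summing the diagrams

Put $m=1$ for walks, and $m=2$ for trees and animals. Let $\tilde F=F$ for walks. For the other two models let
$$\tilde F=F+b\,\partial_bF-\eta\,\partial_\eta F .$$
This multiplies each term of $F$ by $|V(T)|$, so it counts patterns with a second marked vertex. Let $\sigma=\sigma(\eta,\lambda)$ be the coefficient of $\varepsilon$ in $\tilde F$ at $b=1$. Write
$$F\big(1/(1+u\varepsilon),\eta\big)=\sum_kF_k(u,\eta)\,\varepsilon^k,\qquad|u|\le3,\ |\eta|\le1 .$$

**Proposition 8.** For every $\lambda\in\mathbb C$, the function $f=S'^{\,2m+1}\,(\mathcal BF)\circ S$ extends holomorphically to $\Omega$. It is locally bounded there, uniformly in $u,\eta$. The leading singularity of $\mathcal BF$ at $v_*$ is $\gamma\,\partial_\tau^m(1/S')$, where
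$$\gamma=-\lambda\,e^{(\sigma-u)v_*}\ \ \text{for walks},\qquad\gamma=-\frac{\lambda v_*}2\,e^{(\sigma-u)v_*}\ \ \text{for trees and animals}.\tag{23}$$
The same holds at $\bar v_*$, with $\bar v_*$ in place of $v_*$.

*Proof.* Expand $M_\lambda$ over partitions. Suppress every non-root vertex of degree two that forms a singleton block, and call the resulting pair $(T,\pi)$ a *skeleton*. This operation is compatible with the weights $1/|\mathrm{Aut}|$, so
$$F=\sum_{\text{skeletons}}\kappa(\pi)\,(\lambda\eta)^{\mu(T)}A_{T/\pi}.\tag{24}$$

A vertex of degree two in $H=T/\pi$ is either the root alone or a block consisting of two leaves of $T$. A class cannot have two trivial beads of the second kind, because $T$ is connected. For walks the only possibility is the block formed by the two ends of the path. So Proposition 7 applies with the stated $m$.

*Convergence for small $\lambda$.* Suppose $\pi$ has $p$ nonsingleton blocks, containing $p+a$ vertices in total. Then $p\le a$ and $\ell=\mu+a$. At most $p+1$ vertices of $H$ have degree two, so counting degrees gives $E\le4\ell$.

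The weighted number of choices of $T$ is at most $4^E(E+1)^{2\mu}/\mu!\le C^E\mu!$. Given $T$, choose the $p+a$ vertices and assign them to blocks. By (2), the sum of $|\kappa(\pi)|$ is at most
$$\frac{C^E}{p!}\sum_{i_1,\dots,i_p\ge1}|\lambda|^{i_1+\dots+i_p}(i_1+\dots+i_p)^{p+a}\le C^E\sum_{i\ge0}(2e|\lambda|)^i\,i^a .$$
By Proposition 7, the sum defining $f$ is dominated on $\Omega$ by
$$\sum_{\mu,a,i}\frac{C^{\mu+a}\,|\lambda|^\mu\,\mu!}{(\mu+a)!}\,(2e|\lambda|)^i\,i^a\le\sum_\mu(C|\lambda|)^\mu\sum_i\big(2e^{1+C}|\lambda|\big)^i .$$
This is finite for $|\lambda|\le\lambda_0$, for some $\lambda_0>0$.

*The leading coefficient.* We sum (13) over skeletons. In a contributing pair of a skeleton and a class, one trivial bead is a block of two leaves, which has weight $\kappa_2=-\lambda$. Opening the cycle of beads at this block displays $T$ as a chain. Since $T$ is connected, the preimage of each bead is connected.

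Each nontrivial bead can therefore be chosen freely as a pattern with a partition, an entry vertex and an exit vertex. Its total contribution to (13) is $\sigma$.

For walks, a chain with $i$ nontrivial beads has $j_K=i+1$. The sum is
$$-\lambda e^{-uv_*}\sum_i\frac{\sigma^iv_*^i}{i!}.$$
For trees and animals the root is a further trivial bead, so $j_K=i+2$. The root has $i+1$ possible positions, and reversal of the chain gives a factor $\frac12$. The sum is
$$-\frac\lambda2\,e^{-uv_*}\sum_i(i+1)\frac{\sigma^iv_*^{i+1}}{(i+1)!}.$$
This proves (23) for $|\lambda|\le\lambda_0$.

*All $\lambda$.* Only patterns with at most $2k$ edges contribute to $F_k$. Apply (6) and Cauchy's estimate on $|\varepsilon|=1/(6k)$. For $|\lambda|\le\Lambda$ this gives $|F_k|\le C_\Lambda C^kk!$, with $C$ independent of $\Lambda$. So $f$ is entire in $\lambda$ for $v$ in a fixed disc about $0$.

Write $f=\sum_if_i(v)\lambda^i$. We have $|f_i|\le C\lambda_0^{-i}$ on $\Omega$. On the fixed disc we have $|f_i|\le C_\Lambda\Lambda^{-i}$ for every $\Lambda$. By the two-constants theorem, each compact subset of $\Omega$ has a $\theta>0$ such that, on that subset,
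$$|f_i|\le(C\lambda_0^{-i})^{1-\theta}(C_\Lambda\Lambda^{-i})^\theta .$$
Since $\Lambda$ is arbitrary, the series converges locally uniformly on $\Omega\times\mathbb C$.

The coefficient $\gamma$ is a fixed multiple of $f(v_*)$, so it is entire in $\lambda$. The expressions in (23) are entire as well. Hence (23) holds for all $\lambda$. ∎

Now take $\lambda=1$. By Lemma 5, $v(\tau)$ continues, with values in $\Omega$, to a disc of radius greater than $\rho$ slit radially from $t_*$ and $\bar t_*$. On that domain $\mathcal BF(\tau)=f(v(\tau))\,v'(\tau)^{2m+1}$.

Singularity analysis [FS, Ch. VI] gives $F_k=O(k!\,k^{m-3/2}\rho^{-k})$, uniformly in $u,\eta$. For real $u,\eta$ it gives
$$F_k=\frac{2\,(k+m-1)!}{\sqrt{\pi k}}\Big[\operatorname{Re}\big(\gamma A\,t_*^{-k-m+1}\big)+o(\rho^{-k})\Big].\tag{25}$$

## 7. Proof of Theorem 2

It remains to pass from $F$ to the solutions of (4) and (5). We use the calculus of factorially divergent series of Bender [Be] and Borinsky [Bo]. Fix $a\in\mathbb R$ and put $\beta_k=k!\,k^a\rho^{-k}$. Call a series *moderate* if its coefficients are $O(\beta_k)$.

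**Lemma 9.** Let $P(x,\varepsilon)=\sum P_k(x)\varepsilon^k$ have holomorphic coefficients and be moderate uniformly for $x$ near $x_0$.

(a) If $x(\varepsilon)=\sum x_k\varepsilon^k$ is moderate, then
$$[\varepsilon^k]P(x(\varepsilon),\varepsilon)=P_k(x_0)+P_0'(x_0)\,x_k+O(\beta_k/k).$$

(b) If $P_0(x_0)=0\ne P_0'(x_0)$, then the formal solution of $P=0$ with constant term $x_0$ is moderate.

Both statements hold uniformly in additional parameters.

*Proof.* The case $j=2$ and induction give
$$\sum_{k_1+\dots+k_j=k,\ k_i\ge1}\beta_{k_1}\cdots\beta_{k_j}\le C^j\beta_{k-j+1}.$$
For any $C$, the sum of the right side over $2\le j\le k$ is $O(\beta_k/k)$. Taylor expansion about $x_0$ now gives (a). The same estimate shows that products of moderate series are moderate. By (a), so is the reciprocal of a moderate series with nonzero constant term. Part (b) follows from the formula
$$x(\varepsilon)=\frac1{2\pi i}\oint x\,\frac{\partial_xP}{P}\,dx,$$
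taken over a small circle about $x_0$. ∎

From now on let $\beta_k=k!\,k^{m-3/2}\rho^{-k}$.

**Walks.** Equation (4) reads $u=F/\varepsilon$, and $F/\varepsilon=\sigma+O(\varepsilon)$ with $\sigma=-\frac12$. Lemma 9, applied with the weights $\beta_{k+1}$, gives
$$u_0=\sigma,\qquad u_k=F_{k+1}(\sigma)+o(\beta_{k+1}).$$
Since $b=1/(1+u\varepsilon)$, we obtain $a_k=-F_k(\sigma)+o(\beta_k)$. At $u=\sigma$, (23) gives $\gamma=-1$. Then (25) is the first formula of Theorem 2.

**Trees and animals.** By Lemma 9(b), the solution $\eta(u,\varepsilon)=e^{-1}+O(\varepsilon)$ of (5) is moderate, uniformly in $u$. Put
$$P(u,\varepsilon)=\log\xi=\log b-b\,\big(1+F(b,\eta(u,\varepsilon))\big).$$
Since $F_0=0$, Lemma 9(a) gives
$$P_k(u)=-F_k(u,e^{-1})+o(\beta_k).$$

To lowest order $\eta=e^{-b}$, and the derivative of $bF(b,e^{-b})$ at $b=1$ is $\tilde F(1,e^{-1})$. Hence $P_0=-1$, the coefficient $P_1$ does not depend on $u$, and
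$$P_2(u)=-u^2/2+\sigma u+\text{const}.$$
Here $\sigma$ is evaluated at $\eta=e^{-1}$. It equals $-\frac94$ for trees and $-\frac94+\frac1{2e}$ for animals, so $|\sigma|<3$.

Apply Lemma 9(b) to $\varepsilon^{-2}\partial_uP$, with the weights $\beta_{k+2}$. The critical point $u(\varepsilon)$ has $u_0=\sigma$ and $u_k=O(\beta_{k+2})$. Then apply Lemma 9(a) to $\varepsilon^{-2}(P+1-\varepsilon P_1)$. The term containing $u_k$ vanishes because $P_2'(\sigma)=0$. Therefore
$$[\varepsilon^k]\log\xi^*=-F_k(\sigma,e^{-1})+o(\beta_k).$$

Exponentiate, and for animals also apply the map $\xi\mapsto(2/\varepsilon)(e^{\varepsilon\xi/2}-1)$. By Lemma 9(a),
$$a_k=-e^{-1}F_k(\sigma,e^{-1})+o(\beta_k).$$
At $u=\sigma$, (23) gives $\gamma=-v_*/2$. Then (25) is the second formula of Theorem 2. ∎
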